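\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\F}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\tilde}{\widetilde}

\title[Lipschitz stability for non-trapping wave speeds]{Lipschitz stability for the inverse problem for the wave equation with a non-trapping wave speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the recovery of a wave speed $c$ on a compact domain $M\subset\R^n$, $n\ge2$, from the hyperbolic Dirichlet-to-Neumann map $\Lambda$. Liu and Oksanen proved a Lipschitz estimate for the Fourier transform of $c^{-2}$, with a constant that grows exponentially in the frequency. We show that the growth is at most polynomial whenever $(M,c^{-2}dx^2)$ is non-trapping. More precisely, for large $s$,
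\[
\norm{\tilde c^{-2}-c^{-2}}_{H^{-s}(\R^n)}\le C\norm{\tilde\Lambda-\Lambda}
\]
for all wave speeds $\tilde c$ obeying a priori bounds. This gives H\"older stability in each $C^j$ norm with any exponent less than one, with no condition on conjugate points or convexity. Under a further condition on geodesic loops, which holds if the metric is simple or admits a strictly convex function, the estimate is valid with $s=0$, that is, the problem is Lipschitz stable in $L^2(M)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$, let $M\subset\R^n$ be the closure of a bounded domain with smooth boundary, and write $C_+^\infty(M)$ for the smooth, strictly positive functions on $M$. Given $c\in C_+^\infty(M)$, $T>0$ and a smooth function $f$ on $[0,T]\times\p M$ that vanishes near $t=0$, let $u=u^f$ solve
\begin{align}
\label{eq_wave}
&\p_t^2u-c^2\Delta u=0 &&\text{in }(0,T)\times M,
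\\\nonumber &u=f &&\text{on }(0,T)\times\p M,
\\\nonumber &u=\p_tu=0 &&\text{on }\{0\}\times M.
\end{align}
The Dirichlet-to-Neumann map is $\Lambda_{c,T}f:=\p_\nu u^f|_{(0,T)\times\p M}$, where $\nu$ is the Euclidean exterior unit normal. For large $T$ this map determines $c$, as was shown by Belishev's Boundary Control (BC) method \cite{Belishev}. Our subject is the stability of this determination.

Liu and Oksanen \cite{LO} combined the BC method with harmonic exponentials and proved that
\begin{align}
\label{eq_LO}
|\F(\tilde c^{-2}-c^{-2})(\xi)|\le Ce^{2R|\xi|}\norm{\Lambda_{\tilde c,2T}-\Lambda_{c,2T}}_*,\quad\xi\in\R^n,
\end{align}
provided that the wave speeds are bounded from below and satisfy a boundary observability inequality in time $T$ with a common constant. Here $M\subset B(0,R)$, $\F$ is the Fourier transform of the extension by zero, and $\norm{\cdot}_*$ dominates the $H^1\to L^2$ norm on the time interval $(0,T)$. They verified the hypothesis when the metric $c^{-2}dx^2$ admits a strictly convex function without critical points, and $\tilde c$ is bounded in $C^2$ and close to $c$ in $C^1$. Because of the exponential factor, \eqref{eq_LO} yields only a logarithmic modulus of continuity for $c$ itself.

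The known H\"older estimates for $c$ are proved differently. They rely on the geodesic ray transform or on travel times, and they need geometric assumptions that go beyond observability. Indeed, on a non-trapping surface with conjugate points the ray transform is not H\"older stable between any Sobolev spaces \cite{MSU,KRS}.

In this paper we use the waves that are reflected by $\tilde c-c$. We replace the exponential in \eqref{eq_LO} by a polynomial for every non-trapping $c$, and we remove it altogether for a class of geometries that contains those with a strictly convex function.

\subsection{Statement of the main results}

Geodesics always have unit speed with respect to $g=c^{-2}dx^2$, and a geodesic segment in $M$ is allowed to touch $\p M$. Let $L$ be the supremum of the lengths of the geodesic segments in $M$. We call $c$ {\em non-trapping} if $L<\infty$. In the absence of infinite order contacts between geodesics and $\p M$, this is the condition that characterizes observability from $\p M$ in some finite time \cite{BLR,BG}.

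A set $U\subset C_+^\infty(M)$ is {\em $k$-admissible} if it is bounded in $C^k(M)$ and its elements have a common positive lower bound. Here $k\ge0$ is an integer. For real $m\ge1$ we measure the data in the norm
\begin{align*}
\norm{\Lambda}_m:=\sup_{f\ne0}\frac{\norm{\Lambda f}_{L^2((0,T)\times\p M)}}{\norm{f}_{H^m((0,T)\times\p M)}},
\end{align*}
where $f$ is smooth and vanishes near $t=0$. These norms are finite for Dirichlet-to-Neumann maps \cite{LLT}, they become weaker as $m$ grows, and they are all dominated by the norm in \eqref{eq_LO}. The map $c\mapsto\Lambda_{c,T}$ is discontinuous for $m=1$, see \cite{BZ,SUV}, but it is continuous for $m>1$, see the appendix.

Our first result is the following.

\begin{theorem}
\label{thm_main}
Let $c\in C_+^\infty(M)$ be non-trapping and let $T>L$. There is $s_0\ge3/2$, depending only on $M$, $c$ and $T$, with the following property. If $m\ge1$,
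\[
k>s>\max(s_0,\,m-5/4)
\]
and $U$ is $k$-admissible, then there is $C>0$ such that
\begin{align}
\label{eq_main}
\norm{\tilde c^{-2}-c^{-2}}_{H^{-s}(\R^n)}\le C\norm{\Lambda_{\tilde c,T}-\Lambda_{c,T}}_m,\quad\tilde c\in U,
\end{align}
where $\tilde c^{-2}-c^{-2}$ is extended by zero. In particular,
\begin{align}
\label{eq_poly}
|\F(\tilde c^{-2}-c^{-2})(\xi)|\le C(1+|\xi|)^s\norm{\Lambda_{\tilde c,T}-\Lambda_{c,T}}_m,\quad\xi\in\R^n.
\end{align}
\end{theorem}

The speed $\tilde c$ may be trapping, it need not be close to $c$, and it need not agree with $c$ on $\p M$. The measurements are made up to time $T$, whereas \eqref{eq_LO} uses them up to time $2T$.

\begin{corollary}
\label{cor_holder}
Let $c$ be non-trapping, $T>L$, $m\ge1$, $0<\vartheta<1$, and let $j\ge0$ be an integer. There is $k$ such that for each $k$-admissible $U$ there is $C>0$ satisfying
\[
\norm{\tilde c-c}_{C^j(M)}\le C\norm{\Lambda_{\tilde c,T}-\Lambda_{c,T}}_m^\vartheta,\quad\tilde c\in U.
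\]
\end{corollary}

For $m\ge2$ no exponent $\vartheta>1$ is possible, since the direct problem is then Lipschitz continuous. The bound $T>L$ cannot be lowered in general: if $M$ is a ball and $c=1$, then for $T<L$ the data are insensitive to perturbations near the center.

The number $s_0$ reflects the self-intersections of geodesics.

\begin{definition}
A {\em loop} is a geodesic $\gamma:[-\tau,\tau]\to M$, $\tau>0$, with $\gamma(-\tau)=\gamma(\tau)$. A sequence of loops $\gamma_j:[-\tau_j,\tau_j]\to M$ is a {\em chain} if $\gamma_{j+1}(0)=\gamma_j(\tau_j)$ and $\dot\gamma_{j+1}(0)$ is a positive multiple of $\dot\gamma_j(\tau_j)+\dot\gamma_j(-\tau_j)$ for each $j$.
\end{definition}

\begin{theorem}
\label{thm_L2}
Let $c$ be non-trapping, let $T>L$, and suppose that there is no infinite chain of loops. Then Theorem \ref{thm_main} holds with $s_0=3/2$. Moreover, if $1\le m<5/4$, $4k^2>6k+3n$ and $U$ is $k$-admissible, then there is $C>0$ such that
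\begin{align}
\label{eq_L2}
\norm{\tilde c-c}_{L^2(M)}\le C\norm{\Lambda_{\tilde c,T}-\Lambda_{c,T}}_m,\quad\tilde c\in U.
\end{align}
Both assumptions on $c$ are satisfied if $(M,g)$ admits a strictly convex function.
\end{theorem}

Thus, under the convexity assumption and the $C^2$ bound of \cite{LO}, the factor $e^{2R|\xi|}$ in \eqref{eq_LO} can be replaced by $(1+|\xi|)^{3/2+\epsilon}$ for any $\epsilon>0$. It can be replaced by one under a $C^k$ bound, where $k=3$ suffices for $n\le5$. Theorem \ref{thm_L2} also covers all non-trapping metrics without loops. These include the simple metrics, and also the round metric $c=(1+|x|^2)/2$ on any $M$ that contains no complete great circle. The latter has conjugate points as soon as $M$ contains half of a great circle.

The results have the following limitations. Our constants come from a compactness argument and, as in \cite{LO}, they depend on $c$. For general non-trapping $c$ we assume a $C^k$ bound, with $k$ depending on $c$, in place of the uniform observability assumed in \eqref{eq_LO}. We do not know whether \eqref{eq_L2} holds in the presence of infinite chains.

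\subsection{Previous literature}

H\"older stability was established near the Euclidean metric in \cite{SU98}, and for simple metrics in \cite{SU05,BD,Montalto}. Arnaiz and Guillarmou \cite{AG} allow a hyperbolic trapped set, a case that we do not cover, but they exclude conjugate points. Without geometric assumptions the available estimates are of double logarithmic type, see \cite{BILL} for a metric and boundary spectral data, and \cite{FO25} for a potential. To our knowledge, no H\"older estimate was known for general non-trapping wave speeds.

The closest results that allow conjugate points are due to Bao and Zhang \cite{BZ} and to Stefanov, Uhlmann and Vasy \cite{SUV}. For wave speeds that agree near a strictly convex boundary, they show that closeness in $\norm{\cdot}_1$ forces the lens data to coincide. They conclude that $\tilde c=c$ when a rigidity theorem is available: under a condition on the caustics together with smallness and orthogonality conditions in \cite{BZ}, and under a convex foliation condition with $n\ge3$ in \cite{SUV}. In those situations \eqref{eq_L2} with $m=1$ follows from their results. Their argument rests on the discontinuity of the direct problem and is specific to $m=1$. For a potential, Lipschitz estimates have been obtained for the problem linearized at zero \cite{OYY} and, recently, under a foliation by smooth null cones \cite{FO26}.

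Several ingredients of our proof have been used before. The treatment of low frequencies by exact controls and harmonic exponentials is taken from \cite{LO}; we add an energy identity that makes observability for $\tilde c$ unnecessary. Absorbing the error of linearization by interpolation follows Stefanov and Uhlmann \cite{SU09}. Recovering singularities from singly reflected waves is the basis of seismic imaging \cite{Beylkin,Rakesh}. There one usually assumes that an incoming ray, an outgoing ray and the total travel time determine the point of reflection \cite{KSV}. Stolk \cite{Stolk} analyzed the non-local terms that appear when this travel time injectivity condition fails.

That condition can fail on a non-trapping manifold, and our main observation concerns this case. A wave of frequency $\lambda$ that is reflected straight back along its own ray measures the perturbation at the spatial frequency $2\lambda$. Other points can contribute to the same measurement, but only through spatial frequencies strictly smaller than $2\lambda$, since equality would produce a closed geodesic. The problem is therefore triangular with respect to the frequency, and the unwanted terms can be absorbed in $H^{-s}$ for large $s$. Proceeding from low to high frequencies is familiar from numerical inverse scattering \cite{Chen}.

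\section{Low frequencies and the Boundary Control method}
\label{sec_low}

From now on $c$ is non-trapping and $T>L$. We extend $c$ to a smooth positive function on $\R^n$ that equals one outside a compact set. We translate time so that \eqref{eq_wave} is posed on $I:=(-T/2,T/2)$, and write
\begin{align*}
\Upsilon:=I\times\p M,\quad\Lambda:=\Lambda_{c,T},\quad\tilde\Lambda:=\Lambda_{\tilde c,T},\quad
\rho:=\tilde c^{-2}-c^{-2},\quad\delta:=\norm{\tilde\Lambda-\Lambda}_m.
\end{align*}
The function $\rho$ is extended by zero, and norms without an indicated domain are taken over $\R^n$. The solution of \eqref{eq_wave} with the speed $\tilde c$ is denoted by $\tilde u^f$. By a {\em wave} we mean a solution of $\p_t^2u=c^2\Delta u$.

This section is devoted to the following variant of \eqref{eq_LO}.

\begin{theorem}
\label{thm_low}
For each $\xi\in\R^n$ there is $C_\xi>0$ such that
\[
|\F\rho(\xi)|\le C_\xi\big(\delta+\delta^{1/2}\norm{\rho}_{L^2}\big),\quad\tilde c\in C_+^\infty(M).
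\]
\end{theorem}

\subsection{An integral identity}

\begin{lemma}
\label{lem_identity}
Let $f\in C^\infty(\overline\Upsilon)$ vanish near $t=-T/2$, and let $v\in C^\infty(\overline I\times M)$ be a wave that vanishes near $t=T/2$. Then
\begin{align}
\label{eq_identity}
\int_\Upsilon\big((\tilde\Lambda-\Lambda)f\big)\,v\,dS\,dt=\int_{I\times M}\rho\,(\p_t^2\tilde u^f)\,v\,dx\,dt.
\end{align}
\end{lemma}
\begin{proof}
The difference $w=\tilde u^f-u^f$ vanishes on $\Upsilon$ and near $t=-T/2$, and $c^{-2}\p_t^2w-\Delta w=-\rho\,\p_t^2\tilde u^f$. Multiply by $v$ and integrate by parts. The only term that remains on the left-hand side is $-\int_\Upsilon v\,\p_\nu w$.
\end{proof}

\subsection{Controls with a harmonic final state}

We use the geometric control theorem on a closed connected manifold $X$, see \cite{RT,BLR}. It states that if $\omega\subset X$ is open and meets every geodesic of length $T'$, then any Cauchy data in $H^1(X)\times L^2(X)$ can be reached from rest in time $T'$ by a source in $L^2((0,T')\times\omega)$. Its proof, by propagation of singularities and elliptic unique continuation, is unaffected by time independent lower order terms. In particular, it applies to $\p_t^2-c^2\Delta$ on a torus.

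\begin{lemma}
\label{lem_control}
Let $\phi$ be a real harmonic function on $\R^n$. There is a real wave $u_\phi\in C^\infty(\overline I\times M)$ that vanishes near $t=-T/2$ and satisfies
\begin{align}
\label{eq_symmetry}
u_\phi(t)+u_\phi(-t)=\phi,\quad t\in I.
\end{align}
\end{lemma}
\begin{proof}
Let $L<T'<T$. Some compact neighborhood $M_1$ of $M$ contains no geodesic segment of length $T'$, since otherwise a limit of such segments would lie in $M$. Let $X$ be the torus obtained from a large cube containing $M_1$ and $\supp(c-1)$ in its interior. We apply the control theorem on the interval $(-T'/2,T'/2)$, with $\omega=X\setminus M_1$ and with final data equal to $(\phi,0)$ on $M_1$. Restrict the solution to the interior of $M_1$, and continue it by zero for $t<-T'/2$ and by $\phi$ for $t>T'/2$. As $\phi$ is harmonic, the result is a wave for all $t\in\R$.

We take the real part and mollify in $t$, with a mollifier of small support. This gives a wave $u$ that vanishes near $t=-T/2$ and equals $\phi$ near $t=T/2$. It is smooth in $t$ with values in $H^1$, so the equation $\Delta u=c^{-2}\p_t^2u$ and interior elliptic regularity show that it is smooth on $\overline I\times M$. Now set $u_\phi(t):=(u(t)+\phi-u(-t))/2$.
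\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_low}]
Let $\phi$ and $\psi$ be real harmonic functions on $\R^n$. The constants below depend on them but not on $\tilde c$. Put $f:=u_\phi|_\Upsilon$ and $\tilde u:=\tilde u^f$, and note that $u^f=u_\phi$. By \eqref{eq_symmetry}, the function
\[
w(t):=\tilde u(t)+\tilde u(-t)-\phi
\]
vanishes on $\Upsilon$. It solves the wave equation with the speed $\tilde c$, so its energy $e:=\int_M\tilde c^{-2}(\p_tw)^2+|\nabla w|^2\,dx$ does not depend on $t$. At $t=T/2$ we have $w=\tilde u-\phi$ and $\p_tw=\p_t\tilde u$, and also $\int_M\nabla w\cdot\nabla\phi\,dx=0$. Hence
\[
e=\int_M\big(\tilde c^{-2}(\p_t\tilde u)^2+|\nabla\tilde u|^2\big)\big|_{t=T/2}\,dx-\int_M|\nabla\phi|^2dx.
\]
The two integrals are the final energies of $\tilde u^f$ and $u^f$. They are equal to the fluxes $2\int_\Upsilon\p_tf\,\tilde\Lambda f$ and $2\int_\Upsilon\p_tf\,\Lambda f$, respectively. Thus $e\le C\delta$, and Poincar\'e's inequality gives $\norm{w(t)}_{L^2(M)}\le C\delta^{1/2}$ for $t\in I$.

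The wave $v:=\p_tu_\psi$ is even in $t$, vanishes near $t=\pm T/2$ and satisfies $\int_Iv\,dt=\psi$. Therefore
\[
\int_M\rho\,\phi\psi\,dx=2\int_{I\times M}\rho\,\tilde u\,v\,dx\,dt-\int_{I\times M}\rho\,w\,v\,dx\,dt.
\]
The first term on the right is $O(\delta)$, by Lemma \ref{lem_identity} applied to the second primitive in time of $f$. The second term is $O(\delta^{1/2}\norm{\rho}_{L^2})$. By bilinearity, the resulting bound extends to complex harmonic functions. We conclude by taking $\phi=e^{(-i\xi+\eta)\cdot x/2}$ and $\psi=e^{(-i\xi-\eta)\cdot x/2}$, where $\eta\perp\xi$ and $|\eta|=|\xi|$.
\end{proof}

\section{High frequencies and reflected waves}
\label{sec_high}

Let $p(x,\xi):=c(x)|\xi|$ and let $\Phi_t$ be its Hamiltonian flow. Consider $z=(x_0,\xi_0)$ with $x_0\in M$ and $p(z)=1$, and write $\Phi_t(z)=(x(t),\xi(t))$. Then $x(t)$ is a geodesic and $\dot x=c^2\xi$. Let $t_*\in[0,L/2]$ be the largest number for which $x([-t_*,t_*])\subset M$. We say that $t$ is a {\em meeting time} if $x(t)=x(-t)$, and we define the set of {\em echoes} of $z$ by
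\[
\cE(z):=\{(x(t),\xi(t)+\xi(-t));\ 0<t\le t_*,\ x(t)=x(-t)\}.
\]

\begin{lemma}
\label{lem_echo}
At each meeting time $\xi(t)+\xi(-t)\ne0$, and the meeting times are isolated. The set $\cE(z)$ is a finite subset of $\{0<p<2\}$.
\end{lemma}
\begin{proof}
If $\xi(t)=-\xi(-t)$ at a meeting time, then the geodesics $r\mapsto x(r)$ and $r\mapsto x(-r)$ have the same position and velocity at $r=t$. They coincide, and this gives the contradiction $\dot x(0)=0$. It follows that $x(t)-x(-t)$ has a non-zero derivative at each of its zeros. Finally, $p\le2$ at an echo, with equality only if $\xi(t)=\xi(-t)$. In that case the geodesic has period $2t$ and never leaves $M$, which is impossible as $L<\infty$.
\end{proof}

We fix $m\ge1$, a $0$-admissible set $U$ and an integer $N>n$. All estimates in this section are uniform in $\tilde c\in U$ and in the semiclassical parameter $h\in(0,1]$. With $\jb{\xi}=(1+|\xi|^2)^{1/2}$, we set
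\begin{align*}
D_h:=h^{5/2-2m}\delta^2+h^{-3}\norm{\rho}_{L^4}^4,\qquad E_h:=h\norm{\jb{hD}^{-N}\rho}_{L^2}^2.
\end{align*}
For real $a\in C_0^\infty(\R^{2n})$ we define
\[
\mu_h(a):=\operatorname{Re}\,(a(x,hD)\rho,\rho)_{L^2},
\]
where $a(x,hD)$ is the left quantization. Since $\mu_h(a)$ depends only on the values of $a$ over $M$, it makes sense also if the support of $a$ is bounded only in $\xi$. The goal of the section is the following estimate.

\begin{theorem}
\label{thm_high}
Let $z=(x_0,\xi_0)$ be as above and let $V\subset\R^{2n}$ be an open set containing $\cE(z)$. There are non-negative $a\in C_0^\infty(\R^{2n})$ and $b\in C_0^\infty(V)$, independent of $m$, $U$ and $N$, such that $a(x_0,2\xi_0)>0$ and
\[
\mu_h(a)\le\mu_h(b)+C(D_h+E_h).
\]
\end{theorem}

\subsection{Semiclassical preliminaries}

We collect some standard facts, for which we refer to \cite{DS,Zworski}. If $a$ stays in a bounded subset of the Schwartz class, then $\jb{hD}^Na(x,hD)\jb{hD}^N$ is uniformly bounded on $L^2$, and hence
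\begin{align}
\label{eq_bounded}
h\,|(a(x,hD)\rho,\rho)_{L^2}|\le CE_h.
\end{align}
If $M'$ is a neighborhood of $M$, then
\begin{align}
\label{eq_garding}
a\le b\ \text{ on }M'\times\R^n\quad\text{implies}\quad\mu_h(a)\le\mu_h(b)+CE_h.
\end{align}
To see this, multiply $b-a$ by a cutoff in $x$, and apply the sharp G{\aa}rding inequality to the operator $\jb{hD}^N(b-a)(x,hD)\jb{hD}^N$ and the function $\jb{hD}^{-N}\rho$. Note also that $h\norm{\rho}_{H^{-N}}^2\le E_h$.

An $h$-dependent operator is {\em negligible} if its Schwartz kernel is $O(h^\infty)$ in $H^j(\R^{2n})$ for all $j$. For compact $K\subset\{1/2<p<2\}$, let $\Psi(K)$ consist of the operators that equal $b(x,hD;h)$ modulo a negligible operator, where $b$ is supported in $K$ and $b=b_0+O(h)$ in $C^\infty$. The $h$-independent function $b_0$ is the principal symbol.

Let $A$ be the non-negative self-adjoint operator $A\phi=-c\Delta(c\phi)$ on $L^2(\R^n)$. Choose real $F_0,F_1\in C_0^\infty((0,\infty))$ such that $F_0(r)=\sqrt r$ on $[1/9,9]$, $\supp F_1\subset(1/9,9)$ and $F_1=1$ on $[1/4,4]$. Define
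\[
P:=F_0(h^2A),\qquad G(t):=e^{-itP/h}.
\]
The operator $F_j(h^2A)$ is pseudodifferential with principal symbol $F_j(p^2)$. The unitary group $G(t)$ commutes with $A$, so it is uniformly bounded on each Sobolev space, and composition with it preserves negligible operators. For $B\in\Psi(K)$, with $b$ and $b_0$ as above, we use the following two results. Both are uniform for bounded families of operators $B$.

\begin{itemize}
\item[(E)] (Egorov's theorem.) We have $G(t)BG(-t)\in\Psi(\Phi_t(K))$, locally uniformly in $t$, and the principal symbol is $b_0\circ\Phi_{-t}$.
\item[(W)] (The WKB parametrix.) For small $|r|$, the operator $G(r)B$ has, modulo a negligible operator, the kernel
\[
(2\pi h)^{-n}\int e^{i(\varphi(r,x,\xi)-y\cdot\xi)/h}\,e(r,x,\xi;h)\,d\xi.
\]
Here $\p_r\varphi+p(x,\nabla_x\varphi)=0$ and $\varphi|_{r=0}=x\cdot\xi$. The amplitude $e$ is bounded in $C^\infty$, it vanishes unless $(x,\xi)$ is within distance $O(|r|)$ of $K$, and $e|_{r=0}=b$.
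\end{itemize}

Let $\pi(x,\xi)=x$. It follows from (E) that, after subtracting a negligible operator, $G(t)B$ takes values in functions supported in $\pi\Phi_t(K)$.

The Hilbert--Schmidt norm of a bilinear form $\cA$ on $L^2(\R^n)$ is given by $\norm{\cA}_{HS}^2=\sum_{j,l}|\cA(\phi_j,\phi_l)|^2$, where $(\phi_j)$ is an orthonormal basis. It does not change if a unitary operator is applied to either argument.

\subsection{A single meeting of two waves}

\begin{lemma}
\label{lem_meeting}
Let $z_j=(x_*,\xi_j)$, $j=1,2$, satisfy $p(z_j)=1$ and $\xi_1+\xi_2\ne0$, and let $V$ be a neighborhood of $z_*:=(x_*,\xi_1+\xi_2)$. There are compact neighborhoods $K_j$ of $z_j$ and $\epsilon>0$ with the following property. For $B_j\in\Psi(K_j)$ and real $\theta\in C_0^\infty((-\epsilon,\epsilon))$, the form
\[
\cA(\phi,\psi):=\iint\theta(t)\,c^2\rho\,(G(t)B_1\phi)\,(G(-t)B_2\psi)\,dx\,dt
\]
satisfies
\[
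h^{n-1}\norm{\cA}_{HS}^2=\mu_h(a)+O(E_h),
\]
where $a\in C_0^\infty(V)$ is non-negative and is determined by $c$, $\theta$ and the principal symbols $b_j$ of $B_j$. If $\theta(0)b_1(z_1)b_2(z_2)\ne0$, then $a(z_*)>0$.
\end{lemma}
\begin{proof}
Let $k_j(t,t';x,y)$ be the kernel of $G(t)B_jB_j^*G(-t')$. Summing over the basis in both arguments, we find that $\norm{\cA}_{HS}^2=(\mathcal N(c^2\rho),c^2\rho)_{L^2}$, where $\mathcal N$ has the kernel
\[
\iint\theta(t+r)\theta(t)\,k_1(t+r,t;x,y)\,k_2(-t-r,-t;x,y)\,dr\,dt.
\]
The two factors are the kernels of
\[
G(r)\big[G(t)B_1B_1^*G(-t)\big]\quad\text{and}\quad G(-r)\big[G(-t)B_2B_2^*G(t)\big].
\]
We apply (E) to the brackets and then (W). The negligible terms change the kernel of $\mathcal N$ by $O(h^\infty)$ in $C^\infty$, and so they change $\norm{\cA}_{HS}^2$ by $O(h^\infty)\norm{\rho}_{H^{-N}}^2$. We drop them. The product $k_1k_2$ becomes
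\[
(2\pi h)^{-2n}\iint e^{i(\varphi(r,x,\xi)+\varphi(-r,x,\eta)-y\cdot(\xi+\eta))/h}\,e_1(r,t,x,\xi;h)\,e_2(r,t,x,\eta;h)\,d\xi\,d\eta,
\]
where, at $r=0$, $e_1=|b_1\circ\Phi_{-t}|^2+O(h)$ and $e_2=|b_2\circ\Phi_t|^2+O(h)$. If $K_j$ and $\epsilon$ are small, then $(x,\xi,\eta)$ is as close to $(x_*,\xi_1,\xi_2)$ as we wish on the support of the integrand.

Put $\zeta=\xi+\eta$. By the eikonal equation,
\[
\varphi(r,x,\xi)+\varphi(-r,x,\zeta-\xi)=x\cdot\zeta-r\,\sigma(r,x,\zeta,\xi),
\]
where $\sigma$ is smooth and $\sigma_0:=\sigma|_{r=0}=p(x,\xi)-p(x,\zeta-\xi)$. Thus $\mathcal N=\Theta(x,hD;h)$, with
\[
\Theta(x,\zeta;h)=(2\pi h)^{-n}\iiint e^{-ir\sigma/h}\,\theta(t+r)\theta(t)\,e_1e_2\,d\xi\,dr\,dt,
\]
and $\Theta$ is supported in a fixed compact subset of $V$. At $(x,\zeta)=z_*$ and $\xi=\xi_1$ we have
\[
\sigma_0=0,\qquad\nabla_\xi\sigma_0=c(x_*)^2(\xi_1+\xi_2)\ne0.
\]
Hence, for small $K_j$ and $\epsilon$, we may use $\sigma$ as a variable of integration in place of one component of $\xi$. The stationary phase formula in the variables $(r,\sigma)$ gives $\Theta=(2\pi h)^{1-n}(\Theta_0+O(h))$ in $C^\infty$, where
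\[
\Theta_0(x,\zeta)=\int\theta(t)^2\int_{\{\xi;\ \sigma_0=0\}}|b_1(\Phi_{-t}(x,\xi))|^2\,|b_2(\Phi_t(x,\zeta-\xi))|^2\,\frac{dS(\xi)}{|\nabla_\xi\sigma_0|}\,dt.
\]
Let $a:=(2\pi)^{1-n}c^4\Theta_0$. The left symbol of $h^{n-1}c^2\mathcal Nc^2$ is $a+O(h)$ in the Schwartz class, and the asserted formula follows from \eqref{eq_bounded}. The integrand defining $\Theta_0$ is non-negative. If $\theta(0)b_1(z_1)b_2(z_2)\ne0$, it is positive for $(x,\zeta)=z_*$, $t=0$ and $\xi=\xi_1$.
\end{proof}

\subsection{Construction of the waves}
\label{sec_waves}

Let $z$ and $V$ be as in Theorem \ref{thm_high}. By the definition of $t_*$ and Lemma \ref{lem_echo}, there are $t_*<\tau'<\tau<T/2$ such that $(t_*,\tau]$ contains no meeting time and one of the arcs $x([\tau',\tau])$ and $x([-\tau,-\tau'])$ is disjoint from $M$. We may assume that it is the latter. Indeed, replacing $\xi_0$ by $-\xi_0$ interchanges the arcs and maps the echoes by $(x,\xi)\mapsto(x,-\xi)$, and $\mu_h$ is invariant under this map because $\rho$ is real.

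Choose real $\chi\in C^\infty(\R)$ with $\chi(t)=0$ for $t\le-\tau$ and $\chi(t)=1$ for $t\ge-\tau'$. Choose $\kappa\in C_0^\infty(\R^n)$ that equals one near $M$ and has support disjoint from $x([-\tau,-\tau'])$.

Let $t_0=0,t_1,\dots,t_J$ be the meeting times in $[-\tau,\tau]$. They lie in $[-t_*,t_*]$. We apply Lemma \ref{lem_meeting} to each pair $\Phi_{t_j}(z)$, $\Phi_{-t_j}(z)$, with the neighborhood $V$ if $j\ge1$ and with $\R^{2n}$ if $j=0$. This gives $K_{1,j}$, $K_{2,j}$ and $\epsilon_j$. Take real $\theta_j\in C_0^\infty((-\epsilon_j,\epsilon_j))$, equal to one near zero, such that the functions $\theta_j(\cdot-t_j)$ have disjoint supports in $(-\tau',\tau')$. Then
\begin{align}
\label{eq_partition}
\chi(t)\chi(-t)=\sum_{j=0}^J\theta_j(t-t_j)+\theta_\infty(t),
\end{align}
where $\supp\theta_\infty$ is compact and contains no meeting time. Finally, take $q\in C_0^\infty(\{1/2<p<2\})$ with $q(z)=1$, and with a support $K$ so small that
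\begin{itemize}
\item[(a)] $\Phi_{t_j}(K)\subset K_{1,j}$ and $\Phi_{-t_j}(K)\subset K_{2,j}$ for all $j$,
\item[(b)] $\pi\Phi_t(K)\cap\pi\Phi_{-t}(K)=\emptyset$ for $t\in\supp\theta_\infty$,
\item[(c)] $\pi\Phi_t(K)\cap\supp\kappa=\emptyset$ for $t\in[-\tau,-\tau']$.
\end{itemize}
None of these choices involves $m$, $U$ or $N$.

We define
\[
Q:=F_1(h^2A)q(x,hD)\in\Psi(K),\qquad W(t):=c\,G(t)Q.
\]
Since $P^2Q=h^2AQ$, the function $W(t)\phi$ is a smooth wave on $\R^{1+n}$ for each $\phi\in L^2$. By (c) and (E), the operator $Y(t):=\kappa\,(\chi''+2\chi'\p_t)W(t)$ and its $t$-derivatives are negligible. The same then holds, for $t\in\overline I$, for
\[
R(t):=-\int_{-\infty}^tc\,\frac{\sin((t-t')\sqrt A)}{\sqrt A}\,c^{-1}Y(t')\,dt'.
\]
We set
\[
S(t):=\chi(t)W(t)+R(t).
\]
Then $(\p_t^2-c^2\Delta)S=(1-\kappa)(\chi''+2\chi'\p_t)W$. Thus $S(t)\phi$ is a smooth wave on $\overline I\times M$, and it vanishes for $t\le-\tau$. The spectral cutoff in $Q$ and the rescaled Sobolev embedding give, for $t\in\overline I$,
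\begin{align}
\label{eq_S}
\norm{\p_{t,x}^\alpha S(t)}_{L^2\to L^2}\le Ch^{-|\alpha|},\qquad
\norm{\p_{t,x}^\alpha S(t)}_{L^2\to L^\infty}\le Ch^{-|\alpha|-n/2}.
\end{align}

The rays may be tangent to $\p M$, and we need Tataru's trace theorem \cite[Theorem 1]{Tataru} for the time-like hypersurface $\R\times\p M$. It states that if $w$ is a wave on $\R^{1+n}$ and $\theta\in C_0^\infty(\R)$ is a cutoff in time, then
\begin{align}
\label{eq_tataru}
\norm{\theta w}_{H^{3/4}(\R\times\p M)}\le C\big(\norm{w(0)}_{H^1}+\norm{\p_tw(0)}_{L^2}\big).
\end{align}

\begin{lemma}
\label{lem_trace}
For $\psi\in L^2$ and an orthonormal basis $(\phi_j)$ of $L^2$,
\[
\norm{S\psi}_{L^2(\Upsilon)}\le Ch^{-1/4}\norm{\psi}_{L^2},\qquad
\sum_j\norm{S\phi_j}_{H^m(\Upsilon)}^2\le Ch^{-n-2m}.
\]
\end{lemma}
\begin{proof}
It is enough to prove the first bound for $w=W\psi$ with $\norm{\psi}_{L^2}=1$. Take $\theta=1$ on $I$. By \eqref{eq_tataru}, $\theta w=O(h^{-1})$ in $H^{3/4}(\R\times\p M)$. On the other hand $w=\p_tw_1$, where
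\[
w_1:=ih\,c\,G(t)\,(F_1/F_0)(h^2A)\,q(x,hD)\psi
\]
is a wave whose Cauchy data are $O(1)$ in $H^1\times L^2$. Hence $\theta w=\p_t(\theta w_1)-\theta'w_1$ is $O(1)$ in $H^{-1/4}(\R\times\p M)$. Interpolation gives $\theta w=O(h^{-1/4})$ in $L^2(\R\times\p M)$.

By \eqref{eq_S}, $\sum_j|\p^\alpha_{t,x} S\phi_j|^2\le Ch^{-n-2|\alpha|}$ at each point. Integration over $\Upsilon$ gives the second bound for integer $m$. The general case follows from the interpolation inequality for Sobolev norms and H\"older's inequality.
\end{proof}

\subsection{Comparison with the boundary data}

Consider the bilinear form
\[
\cB(\phi,\psi):=\int_{I\times M}\rho\,(\p_t^2S(t)\phi)\,(S(-t)\psi)\,dx\,dt.
\]

\begin{lemma}
\label{lem_data}
We have $h^{n+3}\norm{\cB}_{HS}^2\le CD_h$.
\end{lemma}
\begin{proof}
Let $u(t)=S(t)\phi$, $v(t)=S(-t)\psi$ and $f=u|_\Upsilon$, so that $u=u^f$ on $I\times M$. Let $w=\tilde u^f-u$. By \eqref{eq_identity} and an integration by parts in $t$, we have $\cB=\cB_1+\cB_2$, where
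\[
\cB_1(\phi,\psi)=\int_\Upsilon\big((\tilde\Lambda-\Lambda)f\big)\,v\,dS\,dt,\qquad
\cB_2(\phi,\psi)=\int_{I\times M}\rho\,\p_tw\,\p_tv\,dx\,dt.
\]
By Lemma \ref{lem_trace}, the functional $\cB_1(\phi,\cdot)$ has norm at most $Ch^{-1/4}\delta\norm{S\phi}_{H^m(\Upsilon)}$, and therefore
\[
\norm{\cB_1}_{HS}^2\le Ch^{-1/2-n-2m}\delta^2.
\]

We turn to $\cB_2$. We have $\tilde c^{-2}\p_t^2w-\Delta w=-\rho\,\p_t^2u$, with vanishing initial and boundary data. Thus
\[
\p_tw(t)=-\int_{-T/2}^t\cos\big((t-t')\tilde A^{1/2}\big)\,\tilde c^{\,2}\rho\,\p_t^2u(t')\,dt',
\]
where $\tilde A$ is the Dirichlet realization of $-\tilde c^{\,2}\Delta$. It is self-adjoint on $L^2(M;\tilde c^{-2}dx)$, so the operators $\cos(t\tilde A^{1/2})\tilde c^{\,2}$ are bounded on $L^2(M)$ uniformly in $t$ and $\tilde c\in U$. H\"older's inequality for the Schatten norms gives
\begin{align}
\label{eq_B2}
\norm{\cB_2}_{HS}\le C\sup_{t\in I}\norm{\rho\,\p_t^2S(t)}_{\mathfrak S_4}\,\sup_{t\in I}\norm{\rho\,\p_tS(t)}_{\mathfrak S_4},
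\end{align}
where $\norm{Z}_{\mathfrak S_4}^2=\norm{ZZ^*}_{HS}$. Let $Z=\p_t^jS(t)$ and let $k(x,y)$ be the kernel of $ZZ^*$. As $|k|$ is symmetric, \eqref{eq_S} implies
\begin{align*}
\norm{\rho Z}_{\mathfrak S_4}^4&=\iint\rho(x)^2|k(x,y)|^2\rho(y)^2\,dy\,dx\le\int\rho(x)^4\int|k(x,y)|^2\,dy\,dx
\\&\le\norm{ZZ^*}_{L^2\to L^\infty}^2\norm{\rho}_{L^4}^4\le Ch^{-n-4j}\norm{\rho}_{L^4}^4.
\end{align*}
Inserting this in \eqref{eq_B2}, we get $\norm{\cB_2}_{HS}^2\le Ch^{-n-6}\norm{\rho}_{L^4}^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_high}]
Since $H^N$ is an algebra, the Hilbert--Schmidt norm of a form $\int\rho\,(Z_1\phi)(Z_2\psi)\,dx$ is at most
\[
C\norm{\rho}_{H^{-N}}\norm{Z_1}_{HS(L^2,H^N)}\norm{Z_2}_{HS(L^2,H^N)}.
\]
For the operators that occur below, the last two norms grow at most polynomially in $1/h$. The form is therefore $O(h^\infty)\norm{\rho}_{H^{-N}}$ if one of the two operators is negligible.

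Modulo negligible operators, $-h^2\kappa\,\p_t^2S(t)$ equals $\kappa\,\chi(t)\,c\,G(t)P^2Q$, and $S(-t)$ equals $\chi(-t)\,c\,G(-t)Q$. We substitute these in $\cB$ and use \eqref{eq_partition}. By (b) and (E), for $t\in\supp\theta_\infty$ the two factors have disjoint supports, again modulo negligible operators. Hence
\[
-h^2\cB=\sum_{j=0}^J\cA_j+\cR,\qquad\norm{\cR}_{HS}^2\le CE_h,
\]
where
\[
\cA_j(\phi,\psi):=\iint\theta_j(t)\,c^2\rho\,(G(t+t_j)P^2Q\phi)\,(G(-t-t_j)Q\psi)\,dx\,dt.
\]
Replacing $\phi$ by $G(-t_j)\phi$ and $\psi$ by $G(t_j)\psi$ turns $\cA_j$ into the form in Lemma \ref{lem_meeting}, with $B_1=G(t_j)P^2QG(-t_j)$ and $B_2=G(-t_j)QG(t_j)$. The lemma applies by (a) and (E). Thus $h^{n-1}\norm{\cA_j}_{HS}^2=\mu_h(a_j)+O(E_h)$, where $a_j\ge0$, $a_0(x_0,2\xi_0)>0$, and $a_j\in C_0^\infty(V)$ for $j\ge1$. We have
\[
\norm{\cA_0}_{HS}^2\le(J+2)\Big(\sum_{j=1}^J\norm{\cA_j}_{HS}^2+h^4\norm{\cB}_{HS}^2+\norm{\cR}_{HS}^2\Big).
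\]
Multiplying by $h^{n-1}$ and using Lemma \ref{lem_data}, we obtain the claim with $a=a_0$ and $b=(J+2)\sum_{j=1}^Ja_j$.
\end{proof}

\section{Stability for non-trapping wave speeds}
\label{sec_stability}

Two more lemmas are needed. The first controls the term that is quadratic in $\rho$. The second uses Theorem \ref{thm_low} to remove a compact error. Note that $\rho$ is bounded in $C^k(M)$ when $\tilde c$ ranges over a $k$-admissible set.

\begin{lemma}
\label{lem_interp}
If $0<s<k$ and $U$ is $k$-admissible, then
\[
\norm{\rho}_{L^4}^2\le C\norm{\rho}_{L^\infty}^{1-s/k}\norm{\rho}_{H^{-s}},\quad\tilde c\in U.
\]
\end{lemma}
\begin{proof}
Let $w\in H^k(M)$. Extending $w$ to $\R^n$ by an operator that is bounded both on $L^2$ and on $H^k$, we see that
\begin{align}
\label{eq_duality}
\Big|\int_M\rho\,w\,dx\Big|\le C\norm{\rho}_{H^{-s}}\norm{w}_{L^2(M)}^{1-s/k}\norm{w}_{H^k(M)}^{s/k}.
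\end{align}
The Gagliardo--Nirenberg inequality gives
\[
\norm{\rho}_{W^{j,q_j}(M)}\le C\norm{\rho}_{L^4}^{1-j/k}\norm{\rho}_{C^k(M)}^{j/k},\qquad\frac1{q_j}=\frac{1-j/k}4,\quad0\le j\le k.
\]
If $j_1+j_2+j_3=k$, then $\sum_l1/q_{j_l}=1/2$ and $\sum_l(1-j_l/k)=2$. So the Leibniz rule and H\"older's inequality yield $\norm{\rho^3}_{H^k(M)}\le C\norm{\rho}_{L^4}^2$. Also $\norm{\rho^3}_{L^2}\le\norm{\rho}_{L^\infty}\norm{\rho}_{L^4}^2$. Take $w=\rho^3$ in \eqref{eq_duality} and divide by $\norm{\rho}_{L^4}^2$.
\end{proof}

For $s\ge0$, testing $\rho$ against a cutoff of $e^{-ix\cdot\xi}$ shows that
\begin{align}
\label{eq_fourier}
|\F\rho(\xi)|\le C\jb{\xi}^s\norm{\rho}_{H^{-s}}.
\end{align}

\begin{lemma}
\label{lem_compact}
Let $s\ge0$, let $U$ be $1$-admissible, and let $\rho_j\ne0$ and $\delta_j$ correspond to a sequence $\tilde c_j\in U$. Write $\epsilon_j:=\norm{\rho_j}_{H^{-s}}$ and suppose that $\delta_j=o(\epsilon_j)$. Then $\rho_j\to0$ uniformly. If in addition $\norm{\rho_j}_{L^4}^2=o(\epsilon_j)$, then $\norm{\rho_j}_{H^{-s-1/2}}=o(\epsilon_j)$.
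\end{lemma}
\begin{proof}
The sequence $\epsilon_j$ is bounded, so $\delta_j\to0$, and $\F\rho_j\to0$ pointwise by Theorem \ref{thm_low}. The sequence $\rho_j$ is precompact in $C(M)$ and zero is its only possible limit point. This proves the first claim.

Next, $\delta_j^{1/2}\norm{\rho_j}_{L^2}\le\delta_j+C\norm{\rho_j}_{L^4}^2$. Under the additional hypothesis, Theorem \ref{thm_low} therefore shows that $\F\rho_j/\epsilon_j\to0$ pointwise. By \eqref{eq_fourier} and dominated convergence, the convergence holds in $L^2$ on each ball $|\xi|\le\lambda$. The region $|\xi|>\lambda$ contributes at most $\epsilon_j^2/\lambda$ to $\norm{\rho_j}_{H^{-s-1/2}}^2$, and $\lambda$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By Lemma \ref{lem_echo}, we may apply Theorem \ref{thm_high} with $V=\{0<p<2\}$ at every $z$. A finite sum of the resulting functions $a$ is positive on the compact set $\{x\in M,\ p=2\}$, and the sum of the corresponding functions $b$ has compact support in $V$. In view of \eqref{eq_garding}, there are non-negative $\alpha,\beta\in C_0^\infty((0,\infty))$, with $\alpha(2)>0$ and $\supp\beta\subset(0,2)$, such that
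\begin{align}
\label{eq_triangular}
\mu_h((\alpha-\beta)\circ p)\le C(D_h+E_h),\quad0<h\le1.
\end{align}
The functions $\alpha$ and $\beta$ do not depend on $m$, $U$ or $N$. Since $\supp\beta\subset(0,r_0)$ for some $r_0<2$, there is $s_0\ge3/2$ such that
\begin{align}
\label{eq_mellin}
\lambda_s:=\int_0^\infty(\alpha-\beta)(r)\,r^{2s-1}dr>0,\quad s>s_0.
\end{align}

Let $m$, $s$, $k$ and $U$ be as in the theorem, and take $N>\max(n,s+1/2)$. We multiply \eqref{eq_triangular} by $h^{2s-1}$ and integrate over $0<h<1$. The left-hand side becomes $\operatorname{Re}(a_s(x,D)\rho,\rho)_{L^2}$, where
\[
a_s=p^{-2s}\int_0^p(\alpha-\beta)(r)\,r^{2s-1}dr.
\]
This is a classical symbol of order $-2s$ that equals $\lambda_sp^{-2s}$ for large $|\xi|$. By G{\aa}rding's inequality,
\[
\norm{\rho}_{H^{-s}}^2\le C\operatorname{Re}(a_s(x,D)\rho,\rho)_{L^2}+C'\norm{\rho}_{H^{-s-1/2}}^2.
\]
On the right-hand side, $\int_0^1D_h\,h^{2s-1}dh\le C(\delta^2+\norm{\rho}_{L^4}^4)$, because $s>m-5/4$ and $s>3/2$. Moreover $\int_0^1h^{2s}\jb{h\xi}^{-2N}dh\le C\jb{\xi}^{-2s-1}$, so that $\int_0^1E_h\,h^{2s-1}dh\le C\norm{\rho}_{H^{-s-1/2}}^2$. Altogether,
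\begin{align}
\label{eq_fredholm}
\norm{\rho}_{H^{-s}}\le C\big(\delta+\norm{\rho}_{L^4}^2+\norm{\rho}_{H^{-s-1/2}}\big),\quad\tilde c\in U.
\end{align}

Suppose that \eqref{eq_main} fails. Then there is a sequence in $U$ with $\epsilon_j=\norm{\rho_j}_{H^{-s}}>0$ and $\delta_j=o(\epsilon_j)$. By Lemma \ref{lem_compact}, $\rho_j\to0$ uniformly. Lemma \ref{lem_interp} gives $\norm{\rho_j}_{L^4}^2=o(\epsilon_j)$, and Lemma \ref{lem_compact} then gives $\norm{\rho_j}_{H^{-s-1/2}}=o(\epsilon_j)$. This contradicts \eqref{eq_fredholm}. Hence \eqref{eq_main} holds, and \eqref{eq_poly} follows from \eqref{eq_fourier}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_holder}]
Fix $s>\max(s_0,m-5/4)$ and let $k>\max(s,j+n)$. Taking $w=\rho$ in \eqref{eq_duality} and using \eqref{eq_main}, we get $\norm{\rho}_{L^2}\le C\delta^{k/(k+s)}$. By the Sobolev embedding and interpolation,
\[
\norm{\rho}_{C^j(M)}\le C\norm{\rho}_{H^{j+n}(M)}\le C\norm{\rho}_{L^2}^{1-(j+n)/k}\le C\delta^{(k-j-n)/(k+s)}.
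\]
For large $k$ the exponent exceeds $\vartheta$, and it can be replaced by $\vartheta$ since the left-hand side is bounded. Finally,
\begin{align}
\label{eq_c_rho}
\tilde c-c=-\rho\,c^2\tilde c^{\,2}/(c+\tilde c),
\end{align}
and the factor multiplying $\rho$ is bounded in $C^k(M)$.
\end{proof}

\section{Chains of loops and stability in $L^2$}
\label{sec_loops}

In this section we prove Theorem \ref{thm_L2}, starting with its last statement.

\begin{lemma}
\label{lem_convex}
Suppose that $\ell\in C^2(M)$ has a positive definite Hessian with respect to $g$. Then $c$ is non-trapping and there is no infinite chain of loops.
\end{lemma}
\begin{proof}
There is $\lambda>0$ such that every geodesic $\gamma:[-\tau,\tau]\to M$ satisfies
\[
\ell(\gamma(\tau))+\ell(\gamma(-\tau))-2\ell(\gamma(0))\ge\lambda\tau^2.
\]
As $\ell$ is bounded, so is $\tau$. Along a chain the same inequality reads $\ell(\gamma_{j+1}(0))\ge\ell(\gamma_j(0))+\lambda\tau_j^2/2$. The lengths $2\tau_j$ are bounded from below by the injectivity radius of the extended metric, so the chain is finite.
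\end{proof}

We return to the notation of Section \ref{sec_high}.

\begin{lemma}
\label{lem_no_chain}
Suppose that there is no infinite chain of loops. Then each real $a\in C_0^\infty(\R^n\times(\R^n\setminus0))$ satisfies
\begin{align}
\label{eq_good}
\mu_h(a)\le C(D_h+E_h),\quad0<h\le1,\ \tilde c\in U.
\end{align}
\end{lemma}
\begin{proof}
Call $z\in M\times(\R^n\setminus0)$ {\em good} if \eqref{eq_good} holds for some non-negative $a\in C_0^\infty(\R^{2n})$ with $a(z)>0$. The set of good points is conic. Indeed, for fixed $\lambda>0$ we have $\mu_h(a(x,\lambda\xi))=\mu_{\lambda h}(a)$, the quantities $D_{\lambda h}$ and $E_{\lambda h}$ are comparable to $D_h$ and $E_h$, and \eqref{eq_good} follows from \eqref{eq_bounded} when $h$ is bounded away from zero.

Let $z=(x_0,\xi_0)$ satisfy $x_0\in M$ and $p(z)=1$, and suppose that all its echoes are good. The sum $a'$ of the corresponding functions satisfies \eqref{eq_good}, and $V:=\{a'>0\}$ contains $\cE(z)$. (If there are no echoes, then $a'=0$ and $V$ is empty.) The function $b$ in Theorem \ref{thm_high} satisfies $b\le Ca'$. By \eqref{eq_garding}, the point $(x_0,2\xi_0)$ is good, and so is $z$.

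Thus a point of $\{p=1\}$ that is not good has an echo that is not good. We can rescale this echo to $\{p=1\}$ and repeat the argument indefinitely. Since $\dot x=c^2\xi$, the loops that produce the successive echoes form an infinite chain. Consequently all points are good. By compactness, a given $a$ is dominated, for $x$ near $M$, by a finite sum of functions satisfying \eqref{eq_good}, and we conclude by \eqref{eq_garding}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_L2}]
By Lemma \ref{lem_no_chain}, the estimate \eqref{eq_triangular} holds with $\beta=0$. Then the integral in \eqref{eq_mellin} is positive for all $s$, and the proof of Theorem \ref{thm_main} applies with $s_0=3/2$.

It remains to show \eqref{eq_L2}. Choose a non-negative $\alpha\in C_0^\infty((1,2))$ with $\int\alpha(r)\,dr/r=1$, and let $0<h_1<1$. The Fourier multiplier $\int_{h_1}^1\alpha(h|\xi|)\,dh/h$ is non-negative, and it equals one for $2\le|\xi|\le1/h_1$. We apply \eqref{eq_good} to a symbol that equals $\alpha(|\xi|)$ over $M$, and integrate over $(h_1,1)$ with respect to $dh/h$. The frequencies $|\xi|<2$ are estimated by the $H^{-1/2}$ norm, and the frequencies $|\xi|>1/h_1$ by the $H^{1/4}$ norm. Since $m<5/4$, we obtain
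\begin{align}
\label{eq_truncated}
\norm{\rho}_{L^2}\le C\big(\delta+h_1^{-3/2}\norm{\rho}_{L^4}^2+h_1^{1/4}\norm{\rho}_{H^{1/4}}+\norm{\rho}_{H^{-1/2}}\big),
\end{align}
with $C$ independent of $h_1$ and of $\tilde c\in U$.

Write $\epsilon=\norm{\rho}_{L^2}$. Extension by zero is bounded from $H^{1/4}(M)$ to $H^{1/4}(\R^n)$. Hence interpolation, the Gagliardo--Nirenberg inequality and the $C^k$ bound give
\[
\norm{\rho}_{H^{1/4}}\le C\epsilon^{1-1/(4k)},\qquad
\norm{\rho}_{L^4}^2\le\epsilon\norm{\rho}_{L^\infty}\le C\epsilon^{1+2k/(2k+n)}.
\]
The condition $4k^2>6k+3n$ allows us to choose $\omega$ such that
\[
\frac1k<\omega<\frac{4k}{3(2k+n)}.
\]
With $h_1=\epsilon^\omega$, the second and the third term on the right-hand side of \eqref{eq_truncated} are $o(\epsilon)$ as $\epsilon\to0$.

Suppose that there is a sequence in $U$ with $\epsilon_j=\norm{\rho_j}_{L^2}>0$ and $\delta_j=o(\epsilon_j)$. Lemma \ref{lem_compact} with $s=0$ shows first that $\epsilon_j\to0$. Then $\norm{\rho_j}_{L^4}^2=o(\epsilon_j)$, and the same lemma gives $\norm{\rho_j}_{H^{-1/2}}=o(\epsilon_j)$. Now all the terms on the right-hand side of \eqref{eq_truncated} are $o(\epsilon_j)$, a contradiction. Hence $\norm{\rho}_{L^2}\le C\delta$ on $U$, and \eqref{eq_L2} follows from \eqref{eq_c_rho}.
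\end{proof}

\section*{Appendix: Continuity of the Dirichlet-to-Neumann map}

We justify the remarks on the direct problem that were made in the introduction. They are not used in the proofs above. Let $U$ be $1$-admissible, $\tilde c\in U$ and $w=\tilde u^f-u^f$. Then
\[
\tilde c^{-2}\p_t^2w-\Delta w=-\rho\,u^{\p_t^2f},
\]
with vanishing initial and boundary data. Multiply by $X\cdot\nabla w$, where $X$ is a smooth vector field equal to $\nu$ on $\p M$, integrate by parts and use the energy estimate. This bounds $\norm{\p_\nu w}_{L^2(\Upsilon)}$ by a constant times the $L^2(I\times M)$ norm of the source, uniformly on $U$. Since $f\mapsto u^f$ is bounded from $L^2(\Upsilon)$ to $L^2(I\times M)$ by \cite{LLT}, we get
\[
\norm{\tilde\Lambda-\Lambda}_m\le C\norm{\tilde c-c}_{L^\infty(M)},\quad m\ge2,\ \tilde c\in U.
\]
The bound for $\norm{\tilde\Lambda}_1$ in \cite{LLT} is locally uniform with respect to $\tilde c\in C_+^\infty(M)$. Interpolating between $m=1$ and $m=2$, we see that $\norm{\tilde\Lambda-\Lambda}_m\to0$ as $\tilde c\to c$ in $C^\infty(M)$, first for $1<m<3/2$ and hence for all $m>1$.

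\end{document}
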